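\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oW}{\overline{W}}
\newcommand{\ow}{\overline{w}}
\newcommand{\circuit}[2]{\Sigma^{#1}\Pi\Sigma\Pi^{#2}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\trdeg}{trdeg}

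\title{Explicit Rank Bounds for $\circuit{3}{d}$ circuits via a short proof\\
of the non-linear Edelstein-Kelly theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the non-linear Edelstein-Kelly theorem of
Garg, Oliveira and Sengupta (FOCS 2025). The proof restricts the forms to a generic
plane, differentiates, and counts pairs of nearly orthogonal subspaces. It uses
neither induction on the degree nor Stillman uniformity. For forms of degree at
most $d$ it bounds the transcendence degree by $400d^6$ and the rank by $d^{O(d)}$.

The original statement needs a correction: it is false for $d\ge 3$, because of
degenerate configurations in which the two smaller sets have total degree less than
$d$. We prove it for all other configurations, and we determine exactly how it
fails for the degenerate ones. The rank bound for $\circuit{3}{d}$ identities and
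the resulting polynomial-time PIT algorithm hold without exception.
\end{abstract}

\tableofcontents

\section{Introduction}

Polynomial Identity Testing (PIT) asks for an algorithm that decides whether an
algebraic circuit computes zero. Evaluation at a random point solves the problem,
but efficient deterministic algorithms are known only for special classes of
circuits. One way to obtain them, going back to Dvir and Shpilka \cite{DS07}, is to
prove a \emph{rank bound}: a circuit that vanishes for no trivial reason can involve
only a few independent polynomials. Beecken, Mittmann and Saxena \cite{BMS13}
extended this method to depth four, and Gupta \cite{Gup14} proposed to derive the
necessary rank bounds from non-linear Sylvester-Gallai theorems.

For top fan-in three, this programme was carried out by Peleg and Shpilka
\cite{PS21} for quadratics, and by Garg, Oliveira and Sengupta \cite{GOS25} for every
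constant degree. In this work we give a much shorter proof of the latter result.

\subsection{PIT and generalized Edelstein-Kelly configurations}

A $\circuit{3}{d}$ circuit is an expression $T_1+T_2+T_3$ with $T_i=\prod_j P_{ij}$
and $\deg P_{ij}\le d$. It is an \emph{identity} if it equals zero, \emph{simple} if
the $T_i$ have no common factor, and \emph{minimal} if no non-empty proper subset of
the $T_i$ sums to zero. In an identity, the third gate vanishes wherever the other
two do. The next definition records this property for \emph{forms}, that is,
homogeneous polynomials.

\begin{definition}[Non-linear Edelstein-Kelly configurations \cite{Gup14,GOS25}]
\label{def:ek}
Let $\cA,\cB,\cC$ be disjoint, non-empty, finite sets of irreducible forms of degree
at most $d$ in $S=\K[x_1,\dots,x_N]$, no two of the forms being associate. The triple
is a \emph{$d$-EK configuration} if
\[
\prod_{C\in\cC}C\in\rad(A,B)\qquad\text{for all }A\in\cA,\ B\in\cB,
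\]
and the same holds after any permutation of the three sets. Its \emph{rank} is
$\dim\Span_\K(\cA\cup\cB\cup\cC)$.
\end{definition}

The case $d=1$ is the setting of Edelstein and Kelly \cite{EK66}. The main theorem
of \cite{GOS25} asserts that, in characteristic zero, the rank of every $d$-EK
configuration is bounded by a function of $d$. Taken literally, this is false for
$d\ge3$.

\begin{example}\label{ex:counter}
Let
\[
\cA=\{x^3+y^3+xyz_i : 1\le i\le n\},\qquad \cB=\{x\},\qquad \cC=\{y\}.
\]
Each cubic is irreducible, being linear in $z_i$ with coprime coefficients. Any two
forms from different sets generate an ideal with radical $(x,y)$, and this radical
contains all the forms. So this is a $3$-EK configuration. Its rank and its
transcendence degree are both $n+2$.
\end{example}

In the induction of \cite{GOS25}, a graded quotient turns this example into $n$
independent linear forms and two empty sets, and the linear base case does not hold
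for such a triple. We will show that the mechanism of
Example~\ref{ex:counter} is the only obstruction.

\subsection{Our Results}

Throughout, $\K$ is a field of characteristic zero, and
\[
\tau(d):=400d^6,\qquad \lambda(d):=\binom{\tau(d)+d}{d}=d^{O(d)}.
\]

\begin{theorem}[Rank bound for EK configurations]\label{thm:main}
Let $(\cA,\cB,\cC)$ be a $d$-EK configuration over $\K$, labelled so that $\cA$ is a
largest set. Let $Q$ be the product of the forms in $\cB\cup\cC$.
\begin{enumerate}
\item The forms of the configuration that have degree at most $\deg Q$ have
transcendence degree at most $\tau(d)$, and they span a space of dimension at most
$\lambda(d)$. In particular, if $\deg Q\ge d$, then
\[
\dim\Span_\K(\cA\cup\cB\cup\cC)\le\lambda(d).
\]
\item Whatever the degree of $Q$, the image of $\Span_\K(\cA\cup\cB\cup\cC)$ in
$S/(Q)$ has dimension at most $\lambda(d)$.
\end{enumerate}
\end{theorem}

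The condition $\deg Q\ge d$ holds whenever $|\cB|+|\cC|\ge d$, so it is automatic for
$d\le2$. The first part of the theorem cannot be extended: a single form that it
does not cover already gives a counterexample.

\begin{proposition}[Sharpness]\label{prop:sharp}
In the setting of Theorem~\ref{thm:main}, suppose that some $A\in\cA$ has degree
greater than $\deg Q$. Then, by enlarging $\cA$ and keeping $\cB$ and $\cC$, one
obtains $d$-EK configurations of arbitrarily large rank.
\end{proposition}

The exception does not arise for circuits, so both applications in \cite{GOS25} hold
as stated there. We obtain them with explicit bounds.

\begin{corollary}\label{cor:rank}
In a simple and minimal $\circuit{3}{d}$ identity over $\K$, the polynomials $P_{ij}$
have transcendence degree at most $\tau(d)$ and span a space of dimension at most
$\lambda(d)$.
\end{corollary}

\begin{corollary}\label{cor:pit}
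There is a deterministic black-box identity test, running in time $(dsN)^{O(d^8)}$,
for $N$-variate $\circuit{3}{d}$ circuits over $\K$ with at most $s$ factors in each
gate.
\end{corollary}

The same argument also proves the product Sylvester-Gallai theorem of
\cite{GOS25b}.

\begin{corollary}\label{cor:product}
Let $\cF$ be a finite set of pairwise non-associate irreducible forms of degree at
most $d$ over $\K$. If $\prod_{H\in\cF\setminus\{F,G\}}H\in\rad(F,G)$ for all distinct
$F,G\in\cF$, then $\trdeg\cF\le\tau(d)$ and $\dim\Span_\K\cF\le\lambda(d)$.
\end{corollary}

\subsection{Proof overview}

\paragraph{Step 1 - Linearization:}
Substitute algebraically independent numbers $t_1,\dots,t_n$ for all but two of the
variables. Each form becomes a plane curve $f$. The derivatives of its coefficients
with respect to $t$ span a subspace $W_f\subseteq\C^n$ of dimension at most $d^2$,
which records how the curve moves with $t$. By the Jacobian criterion, it is enough
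to place the spaces $W_f$ in one small subspace. The motion of two curves determines
the motion of their common points. Hence three curves through a moving point have
linearly dependent subspaces.

\paragraph{Step 2 - Scaling:}
For any family of small subspaces, one can divide by a subspace $U$ of bounded
dimension and choose an inner product so that most pairs become nearly orthogonal.
We now measure all motion modulo $U$.

\paragraph{Step 3 - Counting:}
Three nearly orthogonal subspaces are independent, so few pairs of curves can meet
at a moving point. On the other hand, a curve that moves cannot meet many others
only at fixed points. Comparing the two facts shows that the curves of
$\cB\cup\cC$ do not move at all. They then pin down the curves of $\cA$ modulo $Q$.

\subsection{Summary of contributions \& comparison with previous works}

\paragraph{Comparison with \cite{GOS25}.}
That proof lowers the degree one step at a time. It relies on the theorem of Ananyan
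and Hochster \cite{AH20}, the strong algebras and graded quotients of \cite{OS24},
the primality bounds of \cite{GOS25b}, and robust linear Sylvester-Gallai theorems.
To these it adds twisted quotients and a potential function, and its bound is given
by a recursion through the Ananyan-Hochster functions. We use none of these tools.
Our proofs of the rank bounds need only the textbook facts listed in
Section~\ref{sec:prelim}. As we have no induction, we also have no need for the
auxiliary version of the theorem over quotient rings, and we do not treat it.

\paragraph{Sources of the ideas.}
The technique of Step 2 is not new. It comes from the isotropy theorems of Barthe
\cite{Bar98} and Forster \cite{For02}; see also \cite{BCCT08}. Dvir, Saraf and
Wigderson \cite{DSW14} used it to exploit the correlations forced by dependent
triples, and Dvir and Hu \cite{DH16} extended it to subspaces in order to prove a
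Sylvester-Gallai theorem for subspace arrangements. The closest work is that of
Kroeker and Lund \cite{KL26} on point configurations. They choose a quotient by the
same maximization that we use, scale, and then sum correlations along lines, a count
for which they also credit de Borbon and Panov. Lemma~\ref{lem:scaling} is a subspace
version of their quotient and frame lemmas, and we prove it in full.

Differentiating incidence conditions to obtain linear dependencies appears in the
rigidity theorem of Dvir, Garg, Oliveira and Solymosi \cite{DGOS18}. The use of the
Jacobian in PIT, and the substitution in Lemma~\ref{lem:span}, come from
\cite{BMS13}. Shrinking the largest of the three sets is a device of Shpilka
\cite{Shp20}. Lemma~\ref{lem:divides} is an infinitesimal form of the classical fact
that a rational function on a projective curve is determined, up to a scalar, by its
zeros and poles. Our contribution is the reduction of the non-linear problem to the
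spaces $W_f$, the count in Theorem~\ref{thm:core}, and the corrected statement.

\subsection{Related work}

Non-linear Sylvester-Gallai theorems began with Shpilka's result for quadratics
\cite{Shp20}. The radical and product versions were proved in all degrees in
\cite{OS24} and \cite{GOS25b}. Rank bounds for $\circuit{k}{2}$ identities, for every
constant $k$, were obtained in \cite{GOSSS26}.

There is also a route to PIT that avoids Sylvester-Gallai theorems. Using the
normalization of curves, Guo and Wang \cite{GW25} tested $\circuit{3}{d}$ circuits
with a squarefree gate in any characteristic. Guo \cite{Guo26} then removed the
squarefreeness assumption by means of the Mason-Stothers theorem.

\section{Preliminaries}\label{sec:prelim}

We use the following standard facts about fields of characteristic zero.
\begin{itemize}
\item \emph{Jacobian criterion.} The transcendence degree of a finite set of
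polynomials equals the rank of their Jacobian matrix over the field of rational
functions.
\item \emph{Derivations.} A derivation of a field extends to every extension field.
The kernel of a derivation $D$ of $\C$ is an algebraically closed subfield. Indeed,
if $a$ has minimal polynomial $M$ over the kernel, then $M'(a)\,Da=0$ and
$M'(a)\ne0$.
\item \emph{Newton-Puiseux theorem.} The field of formal Puiseux series over an
algebraically closed field is algebraically closed.
\item \emph{B\'ezout's bound.} Two coprime polynomials of degree at most $d$ in
$\C[x,y]$ have at most $d^2$ common zeros.
\end{itemize}

The first lemma allows us to work with transcendence degree alone.

\begin{lemma}\label{lem:span}
If $\cH\subset S$ is a finite set of polynomials of degree at most $d$ and
$\trdeg\cH=r$, then $\dim\Span_\K\cH\le\binom{r+d}{d}$.
\end{lemma}

\begin{proof}
Choose a non-zero $r\times r$ minor of the Jacobian matrix. Keep the $r$ variables
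that index its columns, and substitute elements of $\K$ for the others so that the
minor stays non-zero. This substitution preserves the transcendence degree of the
finitely generated domain $\K[\cH]$. It is therefore injective on $\K[\cH]$, since a
quotient by a non-zero prime has smaller dimension. So $\Span_\K\cH$ embeds in the
space of polynomials of degree at most $d$ in $r$ variables.
\end{proof}

\section{Generic Plane Sections}\label{sec:plane}

\subsection{From forms to curves}

Let $\cF\subset S$ be a non-empty finite set of pairwise non-associate irreducible
forms of degree at most $d$. In each application the hypothesis on $\cF$ is witnessed
by finitely many polynomial identities. Replace $\K$ by the subfield generated by the
coefficients of the forms and of these identities. The forms remain irreducible, and
linear dimensions and transcendence degrees do not change, since they are ranks of
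matrices. We may thus assume that $\K$ is a finitely generated subfield of $\C$.
Adding variables if necessary, write $S=\K[x,y,z_1,\dots,z_n]$.

The product $P$ of the forms in $\cF$ is squarefree. After a linear change of
coordinates, the monomial $y^{\deg P}$ occurs in $P$. The discriminant of $P$ with
respect to $y$ is then a non-zero form in $x,z$. After a linear change of these
variables, it does not vanish at $x=1$, $z=0$. Consequently the binary forms
$F(x,y,0)$, for $F\in\cF$, are squarefree and pairwise coprime. Scale each $F$ so
that $y^{\deg F}$ has coefficient $1$.

Choose $t_1,\dots,t_n\in\C$ algebraically independent over $\K$. The \emph{curve} of
$F\in\cF$ is the polynomial
\[
f(x,y):=F(x,y,t)\in\C[x,y].
\]
It is monic in $y$, and its part of top degree is $F(x,y,0)$. Hence the curves are
squarefree and pairwise coprime. We identify each form with its curve, and we say
that $p\in\C^2$ \emph{lies on} $f$ if $f(p)=0$.

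\subsection{Derivatives of curves and points}

Extend each derivation $\partial/\partial t_i$ of $\K(t)$ to a derivation
$\partial_i$ of $\C$, and put $\nabla c:=(\partial_1c,\dots,\partial_nc)\in\C^n$ for
$c\in\C$. Every linear functional $u=(u_1,\dots,u_n)$ on $\C^n$ gives a derivation
\[
D_u:=u\circ\nabla=\sum_i u_i\partial_i
\]
of $\C$ that vanishes on $\K$. We apply $D_u$ to polynomials coefficient by
coefficient. The top part of a curve $f$ has coefficients in $\K$, so
\begin{equation}\label{eq:drop}
\deg D_uf<\deg f.
\end{equation}

\begin{definition}
For a curve $f$, let $W_f\subseteq\C^n$ be the span of the vectors $\nabla c$, where
$c$ runs over the coefficients of $f$. For a point $p=(a,b)\in\C^2$, let
$w_p:=\nabla a$.
\end{definition}

Only monomials of degree less than $d$ contribute to $W_f$, so
$\dim W_f\le\binom{d+1}{2}\le d^2$. The polynomial $D_uf$ depends only on the
restriction of $u$ to $W_f$, and it is zero exactly when this restriction is zero.

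\begin{lemma}\label{lem:jacobian}
Let $\cH\subset S$ be finite and let $U\subseteq\C^n$ be a subspace. Suppose that
$D_u\bigl(H(x,y,t)\bigr)=0$ for all $H\in\cH$ and all $u$ vanishing on $U$. Then
$\trdeg\cH\le\dim U+2$.
\end{lemma}

\begin{proof}
The substitution $z=t$ embeds $S$ in $\C[x,y]$, so it preserves the rank of the
Jacobian matrix of $\cH$. The hypothesis says that
$\sum_iu_i\,(\partial H/\partial z_i)(x,y,t)=0$ for all $H$. This gives $n-\dim U$
independent linear relations among the $n+2$ columns of the matrix.
\end{proof}

The next two lemmas contain all the algebraic geometry in the proof.

\begin{lemma}[Curves determine points]\label{lem:point}
If $p$ lies on two distinct curves $f$ and $g$, then $w_p\in W_f+W_g$.
\end{lemma}

\begin{proof}
Let $u$ vanish on $W_f+W_g$. The algebraically closed field $k=\ker D_u$ contains the
coefficients of $f$ and $g$. The first coordinate of $p$ is a root of the non-zero
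resultant $\operatorname{Res}_y(f,g)\in k[x]$, so it belongs to $k$. Thus $u(w_p)=0$.
\end{proof}

\begin{lemma}[Points constrain curves]\label{lem:divides}
Let $f,g$ be distinct curves. Suppose that $u$ vanishes on $W_g$, and on $w_p$ for
every common point $p$ of $f$ and $g$. Then $g$ divides $D_uf$.
\end{lemma}

\begin{proof}
We show that $D_uf/f$ has no poles on $g$ and vanishes at infinity. Write $D=D_u$,
$k=\ker D$ and $e=\deg g$. By hypothesis $g\in k[x,y]$, and every common point of $f$
and $g$ has its first coordinate in $k$.

Let $\chi\in\C(x)[T]$ be the characteristic polynomial of multiplication by $Df/f$ on
the $\C(x)$-algebra $\C(x)[y]/(g)$. Over any algebraically closed field containing
$\C(x)$, the polynomial $g$ has $e$ distinct roots $y=\eta_1,\dots,\eta_e$, and
\[
\chi(T)=\prod_{j=1}^e(T-\rho_j),\qquad
\rho_j:=\frac{(Df)(x,\eta_j)}{f(x,\eta_j)}.
\]

Fix $a\in\C$ and take the $\eta_j$ to be Puiseux series in $x-a$. They have
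non-negative order, because $g$ is monic in $y$. We claim that each $\rho_j$ has
non-negative order as well.
\begin{itemize}
\item If $a\notin k$, then the point $(a,\eta_j(a))$ lies on $g$ and hence not on
$f$. So the denominator of $\rho_j$ has order zero.
\item If $a\in k$, then the Newton-Puiseux theorem over $k$ shows that $\eta_j$ has
coefficients in $k$. Applying $D$ to coefficients is a derivation of the field of
Puiseux series, and it kills both $x=a+(x-a)$ and $\eta_j$. So the numerator of
$\rho_j$ is $D$ applied to its denominator. This operation cannot lower the order of
a series.
\end{itemize}
As $a$ was arbitrary, the coefficients of $\chi$ are polynomials in $x$.

Now take the $\eta_j$ to be Puiseux series in $1/x$. The polynomial $x^{-e}g(x,xY)$ is
monic in $Y$ with coefficients in $\C[1/x]$. It follows that
$\eta_j=c_jx+(\text{terms of lower degree})$, where $(1,c_j)$ is a zero of the top
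part of $g$. This is not a zero of the top part of $f$. So the denominator of
$\rho_j$ has degree exactly $\deg f$ in $x$, while the numerator has smaller degree
by \eqref{eq:drop}. The non-leading coefficients of $\chi$ are therefore polynomials
that vanish at infinity, and so $\chi=T^e$.

Thus $Df$ vanishes at all $e$ roots $\eta_j$. Its remainder on division by the monic
polynomial $g$ has degree less than $e$ in $y$, so this remainder is zero.
\end{proof}

\section{Scaling of Subspaces}\label{sec:scaling}

\begin{lemma}\label{lem:scaling}
Let $W_1,\dots,W_\ell$ be subspaces of dimension at most $s$ of a finite-dimensional
complex vector space $V$, and let $\theta>0$. There are a subspace $U$ with
$\dim U\le \ell s/\theta$ and a Hermitian inner product on $V/U$ such that
\[
\sum_{i=1}^\ell\|\pi_i\xi\|^2\le\theta\|\xi\|^2\qquad\text{for all }\xi\in V/U,
\]
where $\pi_i$ is the orthogonal projection onto the image of $W_i$.
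\end{lemma}

\begin{proof}
\emph{The quotient.} Among the subspaces $X$ that maximize
$\sum_i\dim(W_i\cap X)-\theta\dim X$, let $U$ be one of largest dimension. Comparison
with $X=0$ gives $\dim U\le\ell s/\theta$. Every $X\supsetneq U$ gives a strictly
smaller value than $U$, and the image of $W_i$ meets $X/U$ in dimension
$\dim(W_i\cap X)-\dim(W_i\cap U)$. After replacing $V$ by $V/U$, we therefore have
\begin{equation}\label{eq:sparse}
\sum_i\dim(W_i\cap X)<\theta\dim X\qquad\text{for every subspace }X\ne0.
\end{equation}
We may assume that $V=\C^r$ with $r\ge1$, and we discard those $W_i$ that are zero.
Let the columns of the matrix $M_i$ form a basis of $W_i$. We minimize
\[
\Phi(H):=\sum_i\log\det(M_i^*HM_i)-\theta\log\det H
\]
over the positive definite Hermitian matrices $H$ with $H\preceq I$.

\emph{The minimum is attained.} Take a sequence of such matrices along which $\Phi$
tends to its infimum. Let $\mu_1\le\dots\le\mu_r$ be the eigenvalues of a term $H$ of
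the sequence. Put $\mu_{r+1}=1$ and $\delta_j=\log(\mu_{j+1}/\mu_j)\ge0$. After
passing to a subsequence, corresponding orthonormal eigenbases converge to a basis
$e_1,\dots,e_r$. Define
\[
X_j=\Span(e_1,\dots,e_j),\qquad J_i=\{j: W_i\cap X_j\ne W_i\cap X_{j-1}\},
\]
with $X_0=0$, so that $|J_i\cap\{1,\dots,j\}|=\dim(W_i\cap X_j)$.

In the basis $e_1,\dots,e_r$, the last non-zero coordinate of any non-zero vector of
$W_i$ has its index in $J_i$. So, in this basis, the maximal minor of $M_i$ on the
rows $J_i$ is non-zero. Far enough along the sequence, the same minor in the
eigenbasis of $H$ is bounded away from zero. The Cauchy-Binet formula then gives
$\det(M_i^*HM_i)\ge c\prod_{j\in J_i}\mu_j$ for a constant $c>0$. Substituting
$\log\mu_l=-\sum_{j\ge l}\delta_j$, we obtain
\[
\Phi(H)\ge\sum_{j=1}^r\delta_j\Bigl(\theta j-\sum_i\dim(W_i\cap X_j)\Bigr)-O(1).
\]
By \eqref{eq:sparse}, each bracket is a positive constant. Hence the $\delta_j$ are
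bounded and $\mu_1$ stays away from zero. A subsequence therefore converges to a
positive definite minimizer, which we call $H$.

\emph{The inequality.} Give $V$ the inner product defined by $H$, and let $\xi$ be a
unit vector. For $0<\varepsilon<1$, the matrix $H-\varepsilon H\xi\xi^*H$ is positive
definite and is $\preceq H$, so it is admissible. Passing from $H$ to this matrix
multiplies $\det(M_i^*HM_i)$ by $1-\varepsilon\|\pi_i\xi\|^2$ and $\det H$ by
$1-\varepsilon$, as one sees in orthonormal bases of $W_i$ and $V$. By minimality,
\[
\sum_i\log\bigl(1-\varepsilon\|\pi_i\xi\|^2\bigr)\ge\theta\log(1-\varepsilon).
\]
Divide by $-\varepsilon$ and let $\varepsilon\to0$.
\end{proof}

\section{Uniform bounds on Edelstein-Kelly type configurations}

We keep the notation of Section~\ref{sec:plane}.

\subsection{Controlling the two smaller sets}

The following theorem will be applied with $\cD=\cB\cup\cC$.

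\begin{theorem}\label{thm:core}
Let $\cA$ and $\cD$ be sets of curves, not necessarily disjoint, with
$|\cD|\le2|\cA|$. Suppose that, for all distinct $f\in\cA$ and $g\in\cD$, every common
point of $f$ and $g$ lies on a curve of $\cD\setminus\{f,g\}$. Then some subspace
$U\subseteq\C^n$ of dimension at most $384d^6$ contains $W_g$ for all $g\in\cD$.
\end{theorem}

\begin{proof}
Let $m=|\cD|$. If $m\le8d$, take $U=\sum_{g\in\cD}W_g$. Assume from now on that
$m>8d$. Shrinking $\cA$ preserves the hypothesis on common points, so we may assume
that $|\cA|=\lceil m/2\rceil$. Only curves of $\cG:=\cA\cup\cD$ will be considered,
and there are at most $2m$ of them.

Apply Lemma~\ref{lem:scaling} to the spaces $W_g$, $g\in\cG$, with $s=d^2$ and
$\theta=m/(192d^4)$. We obtain a subspace $U$ with $\dim U\le384d^6$, an inner
product on $\C^n/U$, and projections $\pi_g$. A bar denotes the image in $\C^n/U$.

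Call a curve $f$ \emph{fixed} if $\oW_f=0$, and call a point $p$ \emph{fixed} if
$\ow_p=0$. All other curves and points are \emph{moving}. Call two curves $f,g$
\emph{close} if there are unit vectors $v\in\oW_f$ and $v'\in\oW_g$ with
$|\langle v,v'\rangle|\ge1/2$. A moving curve is close to itself, and a fixed curve
is close to no curve. We must show that every curve of $\cD$ is fixed. We begin with
three observations.

\medskip\noindent
\textbf{(a)} \emph{Each curve is close to at most $\kappa:=m/(48d^2)$ curves.}

Let $(\xi_j)$ be an orthonormal basis of $\oW_f$. If $g$ is close to $f$, with $v,v'$
as above, then
$\sum_j\|\pi_g\xi_j\|^2\ge\sum_j|\langle\xi_j,v'\rangle|^2\ge1/4$. The sum of the
left side over all $g\in\cG$ is at most $\theta d^2=\kappa/4$.

\medskip\noindent
\textbf{(b)} \emph{Among any three distinct curves through a moving point, two are
close.}

Let the curves be $f_1,f_2,f_3$ and the point $p$. By Lemma~\ref{lem:point}, the
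non-zero vector $\ow_p$ lies in the sum of any two of the spaces $\oW_{f_i}$. So the
sum of the three spaces is not direct, and there is a non-trivial relation
$v_1+v_2+v_3=0$ with $v_i\in\oW_{f_i}$. Say $v_1$ is the longest vector. Then
$\|v_1\|^2\le|\langle v_1,v_2\rangle|+|\langle v_1,v_3\rangle|$, so $f_1$ is close to
$f_2$ or to $f_3$.

\medskip\noindent
\textbf{(c)} \emph{If $f$ is moving, then all but at most $d-1$ of the curves that are
not close to $f$ meet $f$ in a moving point.}

Choose a functional $u$ on $\C^n/U$ with $D_uf\ne0$. Suppose that $g$ is not close to
$f$ and that all their common points are fixed. Then $g\ne f$ and
$\oW_f\cap\oW_g=0$. So some functional $u'$ on $\C^n/U$ agrees with $u$ on $\oW_f$ and
vanishes on $\oW_g$. By Lemma~\ref{lem:divides}, $g$ divides $D_{u'}f=D_uf$. This
non-zero polynomial does not depend on $g$ and has degree less than $d$. As the
curves are pairwise coprime, there are at most $d-1$ such $g$.

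\medskip\noindent
\emph{At least $m/4$ curves of $\cA$ are fixed.}
Let $\nu$ be the number of moving curves in $\cA$. Let $Z$ be the number of pairs
$(f,g)\in\cA\times\cD$, with $f\ne g$, that share a moving point. By (a) and (c),
\[
Z\ge\nu(m-\kappa-d)\ge\nu m/2.
\]
By hypothesis, a moving point shared by such a pair lies on at least three curves.
Averaging (b) over the triples of curves through this point, we see that at least one
third of the ordered pairs of distinct curves through it are close. By (a) there are
at most $2m\kappa$ ordered close pairs of distinct curves in all, and each has at
most $d^2$ common points. Summing over the points gives
\[
Z\le3\cdot d^2\cdot2m\kappa=m^2/8.
\]
Hence $\nu\le m/4$, and the other curves of $\cA$, at least $m/4$ in number, are
fixed.

\medskip\noindent
\emph{Every curve of $\cD$ is fixed.}
Suppose that $g\in\cD$ is moving. By (c), at least $m/4-d>m/8$ fixed curves $f\in\cA$
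meet $g$ in a moving point $p_f$. These points are distinct, because two fixed curves
meet only in fixed points by Lemma~\ref{lem:point}. By hypothesis, each $p_f$ lies on
a third curve $h$. Since $f$ is close to no curve, (b) shows that $h$ is close to
$g$. A single $h\ne g$ passes through at most $d^2$ of the points $p_f$. So $g$ is
close to more than $m/(8d^2)>\kappa$ curves, which contradicts (a).
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Section~\ref{sec:plane} to $\cF=\cA\cup\cB\cup\cC$, and put $\cD=\cB\cup\cC$ and
$q=Q(x,y,t)$. The relations of Definition~\ref{def:ek} survive the substitution
$z=t$. Thus a common point of a curve of $\cA$ and a curve of $\cB$ lies on a curve
of $\cC$, and likewise with $\cB$ and $\cC$ exchanged. Since $|\cD|\le2|\cA|$,
Theorem~\ref{thm:core} gives a subspace $U$ with $\dim U+2\le\tau(d)$.

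Let $u$ be any functional that vanishes on $U$. Then
\begin{equation}\label{eq:small}
D_ug=0\qquad\text{for all }g\in\cD.
\end{equation}
Let $f\in\cA$ and $g\in\cD$. Every common point $p$ of $f$ and $g$ lies on two
distinct curves of $\cD$, so $w_p\in U$ by Lemma~\ref{lem:point}. By
Lemma~\ref{lem:divides}, $g$ divides $D_uf$. The curves are pairwise coprime, so
together with \eqref{eq:small} this gives
\begin{equation}\label{eq:large}
q\mid D_uf\qquad\text{for all }f\in\cF.
\end{equation}

If $\deg f\le\deg q$, then \eqref{eq:drop} and \eqref{eq:large} force $D_uf=0$. The
first part of the theorem now follows from Lemmas~\ref{lem:jacobian}
and~\ref{lem:span}.

For the second part, divide each $F\in\cF$ by $Q$, which is monic in $y$. This gives
$F=QH+R$ with $\deg R\le d$ and $\deg_yR<\deg Q$. Let $h$ and $r$ be the results of
substituting $z=t$ in $H$ and $R$. Since $D_uq=0$, we have $D_uf=q\,D_uh+D_ur$. By
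\eqref{eq:large}, $q$ divides $D_ur$, and comparing degrees in $y$ gives $D_ur=0$. By
Lemmas~\ref{lem:jacobian} and~\ref{lem:span}, the remainders $R$ span a space of
dimension at most $\lambda(d)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $e=\deg A-\deg Q\ge1$. Add to $\cA$ any number of forms $A+Qv_i^{e}$, where the
$v_i$ are new variables. As polynomials in $v_i$ they are primitive and satisfy
Eisenstein's criterion at the prime $A$, so they are irreducible. They are linearly
independent, and none is associate to an old form. For $G\in\cB\cup\cC$ we have
$(A+Qv_i^e,G)=(A,G)$, while the product over $\cA$ only gains factors. So all the
relations of Definition~\ref{def:ek} continue to hold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
Apply Theorem~\ref{thm:core} with $\cA=\cD=\cF$, and then
Lemmas~\ref{lem:jacobian} and~\ref{lem:span}.
\end{proof}

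\section{Rank bounds and PIT for depth four identities}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
The gates are non-zero by minimality. Let $e$ be their largest degree; we may assume
that $e\ge1$. Homogenize all three gates to degree $e$ with one new variable, and
keep the names $T_1,T_2,T_3$. The new variable does not divide a gate whose degree was
already $e$, so the gates still have no common factor. As they sum to zero, they are
pairwise coprime.

Take the irreducible factors of each gate, up to scalars. These three sets form a
$d$-EK configuration, because each gate lies in the ideal generated by the other two.
Number the gates so that the set $\cA$ of factors of $T_1$ is a largest one, and let
$U$ and $u$ be as in the proof of Theorem~\ref{thm:main}.

By \eqref{eq:small}, $D_u$ kills $T_2(x,y,t)$ and $T_3(x,y,t)$, so it also kills
$T_1(x,y,t)$. Given $f\in\cA$, write $T_1(x,y,t)=f^jh$ with $j\ge1$ and $h$ coprime to
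$f$. Then
\[
j\,h\,D_uf+f\,D_uh=0.
\]
So $f$ divides $D_uf$, and $D_uf=0$ by \eqref{eq:drop}. By Lemma~\ref{lem:jacobian},
the irreducible factors of all three gates have transcendence degree at most
$\tau(d)$. Setting the homogenizing variable to $1$ cannot raise the transcendence
degree, and each $P_{ij}$ is a scalar times a product of the resulting polynomials.
Hence $\trdeg\{P_{ij}\}\le\tau(d)$, and Lemma~\ref{lem:span} bounds the span.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pit}]
We use \cite[Theorem~2]{BMS13} (Theorem~3 in the arXiv version). It concerns
$N$-variate $\circuit{k}{d}$ circuits with $s$ factors in each gate, in characteristic
zero. It states that if $\trdeg\{P_{ij}\}<r$ for every simple and minimal identity of
this kind, then these circuits have a deterministic black-box test running in time
$\operatorname{poly}(drsN)^{rkd^2}$. By Corollary~\ref{cor:rank} we may take $k=3$ and
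$r=\tau(d)+1$.
\end{proof}

\section{Conclusion}

On a generic plane, the non-linear Edelstein-Kelly problem becomes a linear problem
about subspaces of dimension at most $d^2$, and one scaling argument solves it in all
degrees at once. We have not tried to optimize the exponent in $\tau(d)=O(d^6)$. The
identity with gates $x_1\cdots x_d$, $y_1\cdots y_d$ and minus their sum shows that
the true bound is at least $2d$. It would be interesting to close this gap, and to
see whether sections of higher dimension give rank bounds for $\circuit{k}{d}$
identities with $k>3$.

\end{document}
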